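\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Lemma}             {Lemma}
\newtheorem{Corollary}  [Lemma]{Corollary}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Example}    [Lemma]{Example}
\newtheorem{Theorem}    [Lemma]{Theorem}
\newtheorem{Definition} [Lemma]{Definition}

\newcommand{\op}{\operatorname}
\newcommand{\Sym}{\op{Sym}^2}
\newcommand{\Alt}{\op{Alt}^2}
\newcommand{\sgn}{\op{sgn}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}

\title[Squares of staircase characters]{Involutions and the symmetric and exterior squares of staircase characters}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $\chi$ be the irreducible character of the symmetric group which is labelled by the staircase partition $(k,k-1,\dots,1)$. We show that if $k\geq5$ then, with four explicit exceptions, every irreducible character occurs in both the symmetric square and the exterior square of $\chi$. The proof takes place in characteristic $2$, where it starts from a count of involutions.

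We then prove, for all $k$, the refinement of Saxl's conjecture which was proposed by Bessenrodt and Bowman.
\end{abstract}

\maketitle
\thispagestyle{empty}

\section{Introduction}

Let $k$ be a positive integer, set $n:=k(k+1)/2$ and let $\Sigma_n$ be the symmetric group of degree $n$. For a partition $\lambda$ of $n$, we write $[\lambda]$ for the corresponding irreducible character of $\Sigma_n$ and $\lambda'$ for the conjugate partition. So $[\lambda']=[\lambda]\sgn$. Let $\rho:=(k,k-1,\dots,1)$ be the staircase partition and set $\chi:=[\rho]$. The square of $\chi$ is the sum of its symmetric part $\Sym\chi$ and its exterior part $\Alt\chi$.

Recall that J. Saxl conjectured that every irreducible character of $\Sigma_n$ is a constituent of $\chi^2$. C. Bessenrodt and C. Bowman \cite{BB23} made the stronger conjecture that $\Sym\chi$ already contains every irreducible character, except for the sign character when $k\equiv2$ (mod $4$).

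Our main result determines the constituents of both parts of $\chi^2$:

\begin{Theorem}\label{T:main}
Let $k\geq5$ and let $\lambda$ be a partition of $n$. Then $[\lambda]$ occurs in both $\Sym\chi$ and $\Alt\chi$, except in the following cases:
\begin{itemize}
\item[(i)] $[n]$, $[n-1,1]$ and $[n-2,2]$ occur in $\Sym\chi$ but not in $\Alt\chi$.
\item[(ii)] $[1^n]$ occurs only in $\Alt\chi$ if $k\equiv2\pmod4$, and only in $\Sym\chi$ otherwise.
\end{itemize}
\end{Theorem}

After dealing with four small values of $k$, we get the conjecture of Bessenrodt and Bowman:

\begin{Corollary}\label{C:BB}
For all $k\geq1$, every irreducible character of $\Sigma_n$ occurs in $\Sym\chi$, with the sole exception of $[1^n]$ when $k\equiv2\pmod4$.
\end{Corollary}

Families of constituents of $\chi^2$ were found in \cite{PPV,I15,B18,BBS}, and the fourth and third powers of $\chi$ were treated in \cite{LS,HR}. The paper \cite{BBS} exploits the fact that $\chi$ is projective at the prime $2$, as we do. To the best of our recollection, Saxl's conjecture itself was proved in a 2026 preprint of OpenAI \cite{O26}, by following the tensor product of two polytabloids as one or two antidiagonals are removed from the staircase. We cite that preprint from memory, and the idea behind Lemmas \ref{L:band} and \ref{L:path} should be credited to it. We prove the integral statements that we need in full, and we do not assume Saxl's conjecture.

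Removing antidiagonals only deals with partitions which are wide enough. For $\chi^2$ one can pass to the conjugate partition, as $\chi\sgn=\chi$. This is not possible for $\Sym\chi$ or $\Alt\chi$, as Theorem \ref{T:main} itself shows. We get around this with an idea from the work of R. Gow and J. Murray \cite{GM} on quadratic principal indecomposable modules. They decide the type of a projective module after reduction modulo $2$. There the contributions of $g$ and $g^{-1}$ cancel, and what remains is a condition on the values $B(sm,m)$, where $s$ is an involution and $B$ is an invariant form. We obtain a condition of the same kind which forces $[\lambda]$ to occur in both parts of $\chi^2$. As the sign character is trivial modulo $2$, this condition does not distinguish $\lambda$ from $\lambda'$.

We do not treat $\Alt\chi$ completely for $k\leq4$. Nor do we settle the question, raised in \cite{BBS}, of whether $\chi^2$ contains every $2$-principal indecomposable character as a summand.

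\section{Forms on the staircase module}

In this section we recall the construction of Specht modules from \cite{J78} and adapt the method of \cite{GM} to them. Let $R$ be the localisation of ${\mathbb Z}$ at $2$ and set $F:=R/2R$. A lattice is a module for a finite group which is free of finite rank over $R$. We write $\Sigma_Y$ for the symmetric group on a set $Y$, and $V_\lambda$ for a rational representation which affords $[\lambda]$.

Let $\alpha$ be a partition of $|Y|$. A colouring of $Y$ of type $\alpha$ is a map $Y\rightarrow\{1,2,\dots\}$ which takes each value $c$ exactly $\alpha_c$ times. Let $\cD$ be a set partition of $Y$ whose block sizes are the parts of $\alpha'$. The polytabloid $e_\cD$ is the signed sum of all colourings which map each block $D$ bijectively onto $\{1,\dots,|D|\}$. The signs are those of these bijections, relative to some ordering of each block. So $e_\cD$ is determined up to sign. The $R$-span of the polytabloids is the Specht lattice $S^\alpha(Y)$, which affords $[\alpha]$.

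Now let
$$
X=X_k:=\{(i,j)\mid i,j\geq1,\ i+j\leq k+1\}
$$
be the diagram of $\rho$, and set $G:=\Sigma_X$ and $P=P_k:=S^\rho(X)$. The polytabloids in $P$ correspond to the set partitions of $X$ with block sizes $1,2,\dots,k$. We call these staircase partitions. Two examples are the partition $\cR$ into rows and the partition $\cC$ into columns. They are interchanged by the permutation $t:(i,j)\mapsto(j,i)$.

All hook lengths of $\rho$ are odd. So $\chi$ has $2$-defect zero. It follows that $P$ and $P\otimes P$ are projective $RG$-modules, and that every lattice affording $\chi$ has reduction isomorphic to the irreducible module $P/2P$.

The $r$-th antidiagonal of $X$ is $A_r:=\{(i,j)\in X\mid i+j=r+1\}$. It has $r$ cells and it is stabilized by $t$.

\begin{Lemma}\label{L:outer}
Let $A=X_k\backslash X_{k-w}$ be the union of the $w$ largest antidiagonals. If $Y\subseteq X$ meets each row and each column in as many cells as $A$ does, then $Y=A$.
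\begin{proof}
The hypothesis implies that $|Y|=|A|$ and that $i+j$ has the same sum over $Y$ as over $A$. But $i+j$ is strictly larger on $A$ than on $X\backslash A$.
\end{proof}
\end{Lemma}

We say that staircase partitions $\cD$ and $\cE$ are transversal, and write $\cD\perp\cE$, if each block of $\cD$ meets each block of $\cE$ in at most one cell. Let $B_P:P\times P\rightarrow F$ be the reduction of the $G$-invariant symmetric form for which the colourings are orthonormal. The uniqueness of the colouring in the next proof also underlies \cite{I15}.

\begin{Lemma}\label{L:transversal}
Let $\cD$ and $\cE$ be staircase partitions.
\begin{itemize}
\item[(i)] If $\cD\perp\cE$, then the block of $\cD$ of size $i$ meets the block of $\cE$ of size $j$ if and only if $i+j>k$.
\item[(ii)] $B_P(e_\cD,e_\cE)=1$ if $\cD\perp\cE$, and $B_P(e_\cD,e_\cE)=0$ otherwise.
\end{itemize}
\begin{proof}
Suppose that $\cD\perp\cE$. The largest block of $\cD$ meets all $k$ blocks of $\cE$. Deleting it leaves a transversal pair for $k-1$. So (i) follows by induction.

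By (i), a transversal pair is $G$-conjugate to $(\cR,\cC)$. Consider a colouring which occurs in both $e_\cR$ and $e_\cC$. The cells of colour $1$ meet each row and column once. So they form $A_k$, by Lemma \ref{L:outer}. In the same way the cells of colour $2$ form $A_{k-1}$, and so on. Thus there is exactly one such colouring, and $B_P(e_\cR,e_\cC)=1$.

If $\cD$ and $\cE$ are not transversal, there are two cells which share a block of $\cD$ and a block of $\cE$. Their transposition pairs off the colourings common to $e_\cD$ and $e_\cE$. So $B_P(e_\cD,e_\cE)=0$.
\end{proof}
\end{Lemma}

We use $\sigma$ for the flip $x\otimes y\mapsto y\otimes x$ of any tensor square. Set
$$
v=v_k:=e_\cR\otimes te_\cR\in P\otimes P.
$$
Then $\sigma v=tv$. For an $RG$-module $M$, define
$$
M_v:=\{\varphi(v)\mid\varphi\in\op{Hom}_{RG}(P\otimes P,M)\}.
$$
This $R$-submodule of $M$ is stabilized by $t$, as $t\varphi(v)=\varphi\sigma(v)$.

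\begin{Definition}
An $RG$-module $M$ is active if there is $m\in M_v$ such that $tm-m\not\in2M$. A partition $\lambda$ of $n$ is active if every lattice affording $[\lambda]$ is active.
\end{Definition}

\begin{Lemma}\label{L:both}
If some lattice affording $[\lambda]$ is active, then each of $[\lambda]$ and $[\lambda']$ occurs in both $\Sym\chi$ and $\Alt\chi$. Moreover $\lambda$ is active if and only if $\lambda'$ is active.
\begin{proof}
As $P\otimes P$ is projective, $(M/2M)_v$ is the image of $M_v$. So $M$ is active if and only if $M/2M$ is active. Now a lattice $L$ has the same reduction as $L\otimes\sgn$. So one of these is active if and only if the other is. This gives the last statement, and shows that it is enough to prove the first statement for $[\lambda]$.

Let $L$ afford $[\lambda]$ and choose $\varphi:P\otimes P\rightarrow L$ with $t\varphi(v)-\varphi(v)\not\in2L$. Then $\varphi\sigma(v)\ne\pm\varphi(v)$. So $\varphi+\varphi\sigma$ is a non-zero symmetric map and $\varphi-\varphi\sigma$ is a non-zero alternating map.
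\end{proof}
\end{Lemma}

The following criterion is modelled on \cite[Lemmas 4 and 5]{GM}. Set
$$
\begin{aligned}
\Omega&:=\{s\in G\mid s^2=1,\ s\cR\perp\cC\},\\
\Omega^*&:=\{s\in G\mid s^2=1,\ s\cR\perp\cR\mbox{ and }s\cC\perp\cC\}.
\end{aligned}
$$

\begin{Lemma}\label{L:involutions}
Let $M$ be an $FG$-module with a $G$-invariant symmetric bilinear form $B$. Then $M$ is active if there is $m\in M$ such that
$$
\sum_{s\in\Omega}B(sm,m)\ne\sum_{s\in\Omega^*}B(sm,m).
$$
\begin{proof}
Define a $G$-homomorphism $\varphi:P\otimes P\rightarrow M$ by
$$
\varphi(x\otimes y):=\sum_{g\in G}B_P(x,ge_\cC)\,B_P(y,ge_\cR)\,gm.
$$
By Lemma \ref{L:transversal} we have $\varphi(v)=\sum_{g\in\Gamma}gm$, where $\Gamma$ consists of all $g\in G$ with $g\cC\perp\cR$ and $g\cR\perp\cC$. Also $t\Gamma$ consists of all $g\in G$ with $g\cC\perp\cC$ and $g\cR\perp\cR$. Both $\Gamma$ and $t\Gamma$ are closed under inversion, and $B(gm,m)=B(g^{-1}m,m)$. So the terms with $g\ne g^{-1}$ cancel in pairs, leaving
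$$
B(\varphi(v),m)=\sum_{s\in\Omega}B(sm,m),\qquad B(t\varphi(v),m)=\sum_{s\in\Omega^*}B(sm,m).
$$
We conclude that $t\varphi(v)\ne\varphi(v)$.
\end{proof}
\end{Lemma}

\section{The staircase with six cells}

In this section $k=3$. We use Lemma \ref{L:involutions} to find two active modules for $\Sigma_6$. All other active modules in this paper are derived from these two. Number the cells of $X_3$ as
$$
\begin{array}{ccc}1&2&3\\4&5\\6\end{array}
$$
Let $\cD$ be a staircase partition with blocks $D_3,D_2$ and $\{x\}$, where $|D_i|=i$. By Lemma \ref{L:transversal}(i), the elements $s$ with $s^2=1$ and $s\cD\perp\cD$ are the twelve involutions
\begin{equation}\label{E:twelve}
(x\,y)(z\,z'),\quad\mbox{where $y,z\in D_3$, $y\ne z$ and $z'\in D_2$.}
\end{equation}
Comparing these lists for $\cR$ and $\cC$, we get
$$
\Omega^*=\{(24)(36),\ (15)(36),\ (26)(34)\}.
$$
Also an element $s$ with $s^2=1$ lies in $\Omega$ if and only if neither $s\{1,2,3\}$ nor $s\{4,5\}$ contains two cells of the same column. In that case $s(6)$ is in the first column and $s(3)$ is in the first row, by Lemma \ref{L:transversal}(i).

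\begin{Proposition}\label{P:six}
The partition $(3,2,1)$ is active. So too is the permutation module over $F$ on the $3$-subsets of $X_3$.
\begin{proof}
For the first statement it is enough to show that $P/2P$ is active. Take $B=B_P$ and $m=e_\cD$, where $\cD=\{\{1,2,4\},\{3,5\},\{6\}\}$. If $s^2=1$, then $B(sm,m)=1$ exactly when $s$ is one of the involutions \eqref{E:twelve}. The four which contain $(26)$ are not in $\Omega$, and neither are $(16)(34)$ and $(46)(15)$. The remaining six
$$
(16)(23),\ (16)(25),\ (16)(45),\ (46)(13),\ (46)(23),\ (46)(25)
$$
are in $\Omega$. On the other hand, just one of the twelve is in $\Omega^*$, namely $(26)(34)$. So Lemma \ref{L:involutions} applies.

For the second statement, take $B$ to be the form for which the $3$-subsets are orthonormal, and take $m=\{1,2,5\}$. Then $B(sm,m)=1$ exactly when $s$ stabilizes $m$. An element of $\Omega$ which stabilizes $m$ must fix $3$. So there are six such elements:
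$$
1,\ (12),\ (25),\ (46),\ (12)(46),\ (25)(46).
$$
The only element of $\Omega^*$ which stabilizes $m$ is $(15)(36)$. So Lemma \ref{L:involutions} applies again.
\end{proof}
\end{Proposition}

\section{Removing antidiagonals}

Throughout this section $w\in\{1,2\}$ and $k\geq w$. Set $X':=X_{k-w}$, $A:=X\backslash X'$ and $H:=\Sigma_{X'}\times\Sigma_A$. Then $t=t't''$, where $t'\in\Sigma_{X'}$ and $t''\in\Sigma_A$. We write $P':=P_{k-w}$ and $v':=v_{k-w}$.

Let $T$ be $S^{(k)}(A)$ if $w=1$, and $S^{(k,k-1)}(A)$ if $w=2$. The intersections of $A$ with the rows of $X$ define a polytabloid $e''\in T$. Set $p:=e''\otimes t''e''\in T\otimes T$. So $\sigma p=t''p$.

\begin{Lemma}\label{L:band}
Let $M$ be an $RG$-module and let
$$
\psi:(P'\otimes P')\otimes(T\otimes T)\rightarrow M
$$
be an $RH$-homomorphism. Then $\psi(v'\otimes p)\in M_v$.
\begin{proof}
Consider the colourings of $X$ in which $A$ is the set of cells of colour at most $w$. Each consists of a colouring of $X'$ (subtract $w$ from the colours) and a colouring of $A$. Let $\pi$ be the projection onto their span. This commutes with $H$. If $A$ meets each block $D$ of $\cD$ in $\min(w,|D|)$ cells, then $\pi(e_\cD)$ is, up to sign, the tensor product of the polytabloids defined by the restrictions of $\cD$ to $X'$ and to $A$. Otherwise $\pi(e_\cD)=0$. So $\pi$ maps $P$ into $P'\otimes T$. After reordering the factors, $\pi\otimes\pi$ maps $v$ to $v'\otimes p$.

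Now form the relative trace
$$
\varphi:=\sum_{gH\subseteq G}g\,\psi\,(\pi\otimes\pi)\,g^{-1}\in\op{Hom}_{RG}(P\otimes P,M).
$$
The summand for $gH$ vanishes on $v$ unless $gA$ meets each row and each column in as many cells as $A$ does. By Lemma \ref{L:outer} this forces $g\in H$. So $\varphi(v)=\psi(v'\otimes p)$.
\end{proof}
\end{Lemma}

We call a partition $\nu$ of $|A|$ admissible if $w=1$ and $\nu=(k)$, or if $w=2$ and $\nu$ has at most four parts. In the first case set $\epsilon(\nu):=1$. In the second case $\nu$ has one or three odd parts, as $|A|=2k-1$, and we set $\epsilon(\nu):=1$ or $\epsilon(\nu):=-1$, respectively. The decomposition of $[k,k-1]^2$ which appears below is known, see \cite{GWXZ}.

\begin{Lemma}\label{L:path}
The element $p$ generates $T\otimes T$ as $R\Sigma_A$-module. If $\nu$ is admissible, there is a non-zero $\Sigma_A$-homomorphism $\eta:T\otimes T\rightarrow V_\nu$ such that $\eta\sigma=\epsilon(\nu)\eta$.
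\begin{proof}
We may assume that $w=2$. A polytabloid in $T$ corresponds to a matching of $A$ which omits one vertex. It can be identified with the product of the differences $x_a-x_b$ over the edges $ab$, where the $x_a$ are indeterminates. The union of two such matchings consists of one alternating path, which may be a single vertex, and some alternating cycles. For $p$ there are no cycles, as the union is the path
$$
(1,k),\ (1,k-1),\ (2,k-1),\ (2,k-2),\ \dots,\ (k-1,1),\ (k,1).
$$
Every pair of matchings without cycles is $\Sigma_A$-conjugate to this one.

Suppose that a pair has a cycle. Let $ab$ be an edge of the first matching in this cycle and let $z$ be the vertex which the first matching omits. The identity $x_a-x_b=(x_a-x_z)+(x_z-x_b)$ expresses the corresponding tensor as a sum of two tensors with fewer cycles. So $p$ generates $T\otimes T$, by induction.

For the second statement we may extend scalars to ${\mathbb C}$. Set $E:={\mathbb C}^2$, $W:=E\otimes E$ and $N:=2k-1$. The group $\op{SL}(E)\times\op{SL}(E)$ maps onto $\op{SO}(W)$, and the flip $r$ of $W$ is a reflection in $\op{O}(W)$. By Schur--Weyl duality, ${\mathbb C}T\cong\op{Hom}_{\op{SL}(E)}(E,E^{\otimes N})$. So
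$$
{\mathbb C}T\otimes{\mathbb C}T\cong\op{Hom}_{\op{SO}(W)}(W,W^{\otimes N}),
$$
with $\sigma$ acting as conjugation by $r$. Let ${\mathbb S}_\nu$ be the Schur functor. By Schur--Weyl duality for $W$ and Pieri's rule, the multiplicity space of $[\nu]$ is
$$
({\mathbb S}_\nu W\otimes W)^{\op{SO}(W)}=\bigoplus_\kappa({\mathbb S}_\kappa W)^{\op{SO}(W)},
$$
with $\sigma$ acting as $r$. Here $\kappa$ ranges over the partitions with at most four parts which are obtained by adding one cell to $\nu$.

Classically, $({\mathbb S}_\kappa W)^{\op{O}(W)}$ has dimension $1$ if all parts of $\kappa$ are even, and is zero otherwise \cite[Chapter VII]{Mac}. Tensoring with the determinant adds $1$ to each of $\kappa_1,\dots,\kappa_4$. So $({\mathbb S}_\kappa W)^{\op{SO}(W)}$ is non-zero exactly when $\kappa_1,\dots,\kappa_4$ have the same parity. It is then a line, on which $r$ acts as $(-1)^{\kappa_1}$.

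Exactly one of $\nu_1,\dots,\nu_4$ differs in parity from the other three. Increasing it by $1$ gives a partition, and this is the only $\kappa$ which contributes. As $(-1)^{\kappa_1}=\epsilon(\nu)$, the proof is complete.
\end{proof}
\end{Lemma}

Let $c^\lambda_{\mu\nu}$ denote the Littlewood--Richardson coefficient. Our main result here is:

\begin{Proposition}\label{P:step}
Let $\mu$ be an active partition of $|X'|$, let $\nu$ be admissible and suppose that $c^\lambda_{\mu\nu}\ne0$. Then $\lambda$ is active.
\begin{proof}
Let $L$ be a lattice affording $[\lambda]$. Take $\eta$ as in Lemma \ref{L:path} and set $K:=\eta(T\otimes T)$. So $K$ is a lattice which affords $[\nu]$ and is generated by $\eta(p)$. Now $\op{Hom}_{R\Sigma_A}(K,L)$ is a $\Sigma_{X'}$-lattice whose character contains $[\mu]$. Let $L'$ be its intersection with an irreducible submodule of its rational span which affords $[\mu]$.

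As $\mu$ is active, there is a $\Sigma_{X'}$-homomorphism $\theta:P'\otimes P'\rightarrow L'$ such that $f:=\theta(v')$ satisfies $t'f-f\not\in2L'$. Apply Lemma \ref{L:band} to the map $\xi\otimes\zeta\mapsto\theta(\xi)(\eta(\zeta))$. We get that $m:=f(\eta(p))$ belongs to $L_v$. Also $t''\eta(p)=\eta\sigma(p)=\pm\eta(p)$. So
$$
tm-m\equiv(t'f-f)(\eta(p))\pmod{2L}.
$$
Suppose that this element is in $2L$. Then $t'f-f$ maps all of $K$ into $2L$. So $(t'f-f)/2$ lies in $\op{Hom}_{R\Sigma_A}(K,L)$, and hence in $L'$. This contradicts the choice of $\theta$. Thus $L$ is active.
\end{proof}
\end{Proposition}

If every column of the skew diagram $\lambda/\mu$ has length at most $d$, then $c^\lambda_{\mu\nu}\ne0$ for some $\nu$ with at most $d$ parts. To see this, fill each column with $1,2,\dots$ from the top. So we have:

\begin{Corollary}\label{C:step}
A partition $\lambda$ of $n$ is active if it contains an active partition $\mu$ such that one of the following holds:
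\begin{itemize}
\item[(i)] $\lambda/\mu$ has $k$ cells, with at most one in each column.
\item[(ii)] $\lambda/\mu$ has $2k-1$ cells, with at most four in each column.
\end{itemize}
\end{Corollary}

\section{Constituents of the symmetric and exterior squares}

Set $\delta:=(3,2,1)$. A partition which does not contain $\delta$ has at most two rows, or has at most two columns, or is a hook. We begin with the other partitions.

\begin{Proposition}\label{P:generic}
If $k\geq5$, then every partition $\lambda$ of $n$ which contains $\delta$ is active.
\begin{proof}
We use induction on $k$. By Lemma \ref{L:both} we may replace $\lambda$ by $\lambda'$ at any stage. Let $\lambda^{(d)}$ be the partition whose $j$-th column has length $\max(\lambda'_j-d,\delta'_j)$. Then $\delta\subseteq\lambda^{(d)}\subseteq\lambda$. If $\lambda^{(d)}\subseteq\mu\subseteq\lambda$, then the columns of $\lambda/\mu$ have length at most $d$.

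Suppose first that $k=5$. Then $\lambda/\delta$ has $9$ cells. Assume that it has a row and a column which are both longer than $4$. Then these meet in a cell $(i,j)$ and their union is $\lambda/\delta$. If $i>1$, then $(1,4)$ and $(1,5)$ belong to $\lambda/\delta$, and one of them is outside this union. So $i=1$, and likewise $j=1$. This is absurd, as $(1,1)\in\delta$. So we may assume that all columns of $\lambda/\delta$ have length at most $4$. Then $\lambda$ is active, by Proposition \ref{P:six} and Corollary \ref{C:step}(ii).

Suppose next that $k=6$. Then $\lambda/\delta$ has $15$ cells. If it has at least six non-empty columns, we can choose $\mu$ with $\lambda^{(1)}\subseteq\mu\subseteq\lambda$ and $|\lambda/\mu|=6$. Then the case $k=5$ and Corollary \ref{C:step}(i) show that $\lambda$ is active. So we may assume that $\lambda/\delta$ has at most five non-empty columns and at most five non-empty rows.

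If there were only three non-empty columns, they would occupy the same five rows, and one of them would be the first column. This is impossible, as only the first column of $\lambda/\delta$ can start in row $4$. So there are at least four. Let $\delta^+$ be obtained from $\delta$ by adding the top cell of each of them. Then $\lambda^{(4)}\subseteq\delta^+$ and $|\delta^+/\delta|\geq4$. Also $|\lambda^{(4)}/\delta|\leq3$, as this is the number of columns of length $5$. So there is a partition $\mu$ of $10$ with $\lambda^{(4)}\subseteq\mu\subseteq\delta^+$. Now $\mu$ is active, by Proposition \ref{P:six} and Corollary \ref{C:step}(i). Then $\lambda$ is active, by Corollary \ref{C:step}(ii).

Finally suppose that $k\geq7$. Let $a$ be the sum of $\min(4,h)$ over the column lengths $h$ of $\lambda/\delta$. Define $b$ in the same way for the rows. We claim that $a\geq2k-1$ or $b\geq2k-1$.

Suppose not, and let $\lambda/\delta$ have $x$ columns and $y$ rows which are longer than $4$. As $n-6\geq2k-1$, neither $x$ nor $y$ is zero. As $4x\leq a$ and $4y\leq b$, we get $1\leq x,y\leq(k-1)/2$. The short columns contain $a-4x$ cells, the short rows contain $b-4y$ cells, and there are at most $xy$ other cells. So
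$$
n-6\leq4k-4-4x-4y+xy.
$$
The right hand side is affine in each of $x$ and $y$. Evaluating it at the extreme values, we see that it is at most $\max(4k-11,(k-1)^2/4)$. But $n-6-(4k-11)=(k-2)(k-5)/2>0$ and $n-6>(k-1)^2/4$. This proves the claim.

We may assume that $a\geq2k-1$. As $a=|\lambda/\lambda^{(4)}|$, there is $\mu$ with $\lambda^{(4)}\subseteq\mu\subseteq\lambda$ and $|\lambda/\mu|=2k-1$. By induction $\mu$ is active. So $\lambda$ is active, by Corollary \ref{C:step}(ii).
\end{proof}
\end{Proposition}

For two-part partitions and hooks we use the second module of Proposition \ref{P:six}:

\begin{Proposition}\label{P:thin}
Let $k\geq4$ and $3\leq j\leq\min(n/2,n-k-3)$. Then each of $[n-j,j]$ and $[n-j,1^j]$ is afforded by an active lattice.
\begin{proof}
Let $M$ be the permutation module over $F$ on the $j$-subsets of $X$, and let $B$ be the form for which these subsets are orthonormal. We have $j-3\leq4+5+\dots+(k-1)$. So we can write $j-3=i_4+\dots+i_k$, where $0\leq i_r\leq r$, $i_k=0$, and $0<i_r<r$ for at most one value of $r$.

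Map each $3$-subset $U_3$ of $X_3$ to the sum of all sets $U_3\cup U_4\cup\dots\cup U_k$ with $U_r\subseteq A_r$ and $|U_r|=i_r$ for $r\geq4$. This defines an injective $\Sigma_{X_3}$-homomorphism into the fixed points of $\Sigma_{A_4}\times\dots\times\Sigma_{A_k}$ on $M$. Apply Proposition \ref{P:six}, and then Lemma \ref{L:band} with $w=1$ for the staircases of sizes $4,\dots,k$ in turn. We get $m\in M_v$ such that $z:=tm-m$ is a non-zero element of the image of this homomorphism.

Number the cells of $X$ from $1$ to $n$, taking first the $A_r$ with $i_r=0$, then $X_3$, then the $A_r$ with $0<i_r<r$, if there is one, and last the $A_r$ with $i_r=r$. Among the subsets which occur in $z$, choose $U$ so that the sum of its elements is minimal.

Every initial segment of $X$ has at least as many cells outside $U$ as inside $U$. Indeed, the first group has at least $k$ cells, none of them in $U$. The second has three cells in $U$ and three outside. The third has fewer than $k$ cells in $U$. In the last group, the excess of cells outside $U$ decreases steadily to $n-2j\geq0$. So there is an injection $u\mapsto u^*$ from $U$ to $X\backslash U$ with $u^*<u$ for all $u$.

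Let $h\in M$ be the sum of the $2^j$ sets obtained from $U$ by replacing some of its elements $u$ by $u^*$. By minimality, $U$ is the only one of these sets which occurs in $z$. So $B(z,h)=1$.

Now $h$ is the reduction of a polytabloid in $S^{(n-j,j)}(X)$. The form $B$ gives a homomorphism from $M$ to the reduction of the dual of this Specht lattice, and the image of $z$ is non-zero. So the dual lattice is active. It affords $[n-j,j]$.

Next let $L$ be the $j$-th exterior power of $RX/R\omega$, where $\omega$ is the sum of the cells. Then $L$ affords $[n-j,1^j]$. Also $L/2L\cong M/M_0$, where $M_0$ is spanned by the sums of all $j$-subsets which contain a given $(j-1)$-subset. Each $(j-1)$-subset lies in either none or two of the terms of $h$. So $B(M_0,h)=0$. Thus $z\not\in M_0$, and $L$ is active.
\end{proof}
\end{Proposition}

Eight partitions remain. Constituents of this kind are studied in \cite{BB23}, but we include the short calculation.

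\begin{Lemma}\label{L:eight}
Let $k\geq3$. Then statements {\rm(i)} and {\rm(ii)} of Theorem \ref{T:main} hold. If $k\geq4$, then each of $[n-2,1^2]$, $[3,1^{n-3}]$, $[2^2,1^{n-4}]$ and $[2,1^{n-2}]$ occurs in both $\Sym\chi$ and $\Alt\chi$.
\begin{proof}
Up to a scalar, $V:={\mathbb Q}P$ has a unique non-zero bilinear form $\beta$ such that $\beta(gx,gy)=\sgn(g)\beta(x,y)$ for all $g\in G$. The functional $\beta(e_\cR,-)$ is non-zero and invariant under the row group of $X$. By Young's rule such a functional is unique up to a scalar. So it is a multiple of the coefficient of the colouring $(i,j)\mapsto i$. This colouring occurs in $e_\cC$. Hence $\beta(v)\ne0$, while $\beta(\sigma v)=\beta(tv)=\sgn(t)\beta(v)$. Now $t$ is a product of $\lfloor k^2/4\rfloor$ transpositions, and this number is odd exactly when $k\equiv2$ (mod $4$). This proves (ii).

For a character $\Psi$ of $G$, set $\gamma(\Psi):=\langle\chi^2,\Psi\rangle$ and $\tau(\Psi):=\langle\Sym\chi-\Alt\chi,\Psi\rangle$. Let $Y$ be $\Sigma_{n-1}$ or $\Sigma_{n-2}\times\Sigma_2$. The restriction of $\chi$ to $Y$ is multiplicity free. In the first case it has $k$ constituents, one for each corner of $X$. In the second case it has $k(k-1)$ constituents, two for each pair of corners.

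Let $\zeta$ be a linear character of $Y$. Then multiplication by $\zeta$ permutes these constituents. So $\gamma(\zeta{\uparrow^G})$ is the number of constituents. Also $\tau(\zeta{\uparrow^G})$ is the trace of $\sigma$ on the $\zeta$-isotypic part of $V\otimes V$. It is therefore a sum of signs, one for each constituent fixed by $\zeta$, and all signs are positive if $\zeta$ is trivial. For $Y=\Sigma_{n-1}$, at most one constituent is fixed by $\sgn$. For $Y=\Sigma_{n-2}\times\Sigma_2$, none is fixed if $\zeta$ is non-trivial on $\Sigma_2$, and at most $k$ are fixed by $\sgn\times1$. Decomposing the induced characters by Pieri's rule, we get:
$$
\begin{array}{l|c|l}
\lambda&\gamma&\tau\\\hline
(n)&1&\tau=1\\
(n-1,1)&k-1&\tau=k-1\\
(n-2,2)&k^2-2k&\tau=k^2-2k\\
(n-2,1^2)&(k-1)^2&\tau=1-k\\
(2,1^{n-2})&k-1&|\tau|\leq2\\
(2^2,1^{n-4})&k^2-2k&|\tau|\leq1\\
(3,1^{n-3})&(k-1)^2&|\tau|\leq k+2
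\end{array}
$$
The first three rows give (i). If $k\geq4$, then $|\tau|<\gamma$ in the last four rows.
\end{proof}
\end{Lemma}

We can now prove Theorem \ref{T:main}. Let $k\geq5$. If $\lambda$ contains $\delta$, then Proposition \ref{P:generic} and Lemma \ref{L:both} show that $[\lambda]$ occurs in both $\Sym\chi$ and $\Alt\chi$. Otherwise $\lambda$ or $\lambda'$ is $(n-j,j)$ or $(n-j,1^j)$, for some $j\leq n/2$. As $k\geq5$, we have $\lfloor n/2\rfloor\leq n-k-3$. So if $j\geq3$, the same conclusion follows from Proposition \ref{P:thin} and Lemma \ref{L:both}. If $j\leq2$, then $\lambda$ is one of the eight partitions of Lemma \ref{L:eight}. This completes the proof.

\section{Small staircases}

In this section we verify Corollary \ref{C:BB} for $k\leq4$. It is trivial for $k=1$. For $k=2$ we have $\Sym\chi=[3]+[2,1]$ and $\Alt\chi=[1^3]$. The other two cases use:

\begin{Lemma}\label{L:signed}
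Let $k\in\{3,4\}$ and $w=2$. Let $\mu$ be a partition of $|X'|$, with $\epsilon(\mu):=-1$ if $\mu=(1^3)$ and $\epsilon(\mu):=1$ otherwise. Suppose that $\nu$ is admissible, $\epsilon(\nu)=\epsilon(\mu)$ and $c^\lambda_{\mu\nu}\ne0$. Then $[\lambda]$ occurs in $\Sym\chi$.
\begin{proof}
There is a $\Sigma_{X'}$-homomorphism $\theta:P'\otimes P'\rightarrow V_\mu$ with $\theta(v')\ne0$ and $\theta\sigma=\epsilon(\mu)\theta$. This is clear if $k=3$. If $k=4$, it is Lemma \ref{L:path} for the staircase $X_2$. Take $\eta$ as in Lemma \ref{L:path} and compose $\theta\otimes\eta$ with an $H$-embedding of $V_\mu\otimes V_\nu$ in $V_\lambda$. Then Lemma \ref{L:band} gives $\varphi:P\otimes P\rightarrow V_\lambda$ with $t\varphi(v)=\varphi(v)\ne0$. So $\varphi+\varphi\sigma\ne0$.
\end{proof}
\end{Lemma}

\begin{Example}
$k=3$. By Lemma \ref{L:signed}, $[\lambda]$ occurs in $\Sym\chi$ whenever $\lambda$ contains $(5)$, $(4,1)$, $(3,2)$ or $(2,2,1)$. This leaves $[3,1^3]$, $[2,1^4]$ and $[1^6]$. The last of these occurs by Lemma \ref{L:eight}. An outer automorphism of $\Sigma_6$ fixes $\chi$ and maps the first two to $[4,1^2]$ and $[3,3]$. So they occur as well.

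The same automorphism interchanges $[5,1]$ and $[2^3]$. So $[2^3]$ does not occur in $\Alt\chi$. In particular Theorem \ref{T:main} does not extend to $k=3$.
\end{Example}

\begin{Example}
$k=4$. There are $42$ partitions of $10$. Eight arise by adding to $\delta$ four cells in distinct columns. These and their conjugates are $15$ partitions, which are active by Proposition \ref{P:six} and Corollary \ref{C:step}(i). Proposition \ref{P:thin} deals with $(7,3)$, $(7,1^3)$ and their conjugates, and Lemma \ref{L:eight} deals with eight more. Lemma \ref{L:signed} applies to the remaining $15$ partitions, with the following choices:
$$
\begin{array}{l|l|l}
\mu&\nu&\lambda\\\hline
(2,1)&(4,3)&(6,4),\ (5,5),\ (5,4,1),\ (4,4,2),\ (4,4,1,1)\\
(3)&(4,3)&(4,3,3)\\
(2,1)&(2^3,1)&(4,2^3),\ (3,3,2,2),\ (3,2^3,1),\ (2^5),\ (2^4,1^2)\\
(2,1)&(3,2,2)&(3^3,1)\\
(1^3)&(5,1,1)&(6,1^4),\ (5,2,1^3),\ (5,1^5)
\end{array}
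$$
So $\Sym\chi$ contains every irreducible character of $\Sigma_{10}$.
\end{Example}

Together with Theorem \ref{T:main}, these examples prove Corollary \ref{C:BB}.

\begin{thebibliography}{GWXZ}

\bibitem[B18]{B18} C. Bessenrodt, Critical classes, Kronecker products of spin characters, and the Saxl conjecture, Algebr. Comb. 1 (2018).

\bibitem[BB23]{BB23} C. Bessenrodt, C. Bowman, Splitting Kronecker squares, $2$-decomposition numbers, Catalan combinatorics, and the Saxl conjecture, Algebr. Comb. 6 (2023).

\bibitem[BBS]{BBS} C. Bessenrodt, C. Bowman, L. Sutton, Kronecker positivity and $2$-modular representation theory, Trans. Amer. Math. Soc. Ser. B 8 (2021).

\bibitem[GWXZ]{GWXZ} A. Garsia, N. Wallach, G. Xin, M. Zabrocki, Kronecker coefficients via symmetric functions and constant term identities, Internat. J. Algebra Comput. 22 (2012).

\bibitem[GM]{GM} R. Gow, J. C. Murray, Quadratic principal indecomposable modules and strongly real elements of finite groups, arXiv:1803.03182.

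\bibitem[HR]{HR} N. Harman, C. Ryba, A tensor-cube version of the Saxl conjecture, Algebr. Comb. 6 (2023).

\bibitem[I15]{I15} C. Ikenmeyer, The Saxl conjecture and the dominance order, Discrete Math. 338 (2015).

\bibitem[J78]{J78} G. D. James, The representation theory of the symmetric groups, Lecture Notes in Math. 682, Springer, 1978.

\bibitem[LS]{LS} S. Luo, M. Sellke, The Saxl conjecture for fourth powers via the semigroup property, J. Algebraic Combin. 45 (2017).

\bibitem[Mac]{Mac} I. G. Macdonald, Symmetric functions and Hall polynomials, 2nd ed., Oxford University Press, 1995.

\bibitem[O26]{O26} OpenAI, preprint on Saxl's conjecture, 2026 (cited from memory).

\bibitem[PPV]{PPV} I. Pak, G. Panova, E. Vallejo, Kronecker products, characters, partitions, and the tensor square conjectures, Adv. Math. 288 (2016).

\end{thebibliography}

\end{document}
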